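\documentclass[]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}

\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\GL}{GL}

\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\mc#1{{\mathcal #1}}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\G}{\Gamma}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\QQ}{{\bf Q}}
\newcommand{\PP}{{\bf P}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}

\newcommand{\obra}[3]{{\sc #1} {\em #2}. {#3}.}

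\title[Multisummability and a flower theorem for formal curves]
{Multisummability and a flower theorem for formal invariant curves of diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a germ of holomorphic diffeomorphism at $0\in\C^n$ and let $\G$ be a formal invariant curve such that $F|_\G$ is tangent to the identity of finite order $q+1$. We prove that $\G$ is multisummable, and that its sums provide a complete flower of $q$ attracting and $q$ repelling parabolic curves of $F$ asymptotic to $\G$. Nothing is assumed about the dimension, the singularity of $\G$ or the behavior of $F$ transversally to $\G$. This answers a question of L\'opez-Hernanz and Sanz S\'anchez.
\end{abstract}
\maketitle

\section{Introduction}

Our first result extends the Leau--Fatou flower theorem to formal curves.

\begin{Theorem}\label{Theorem1}
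Let $F$ be a germ of holomorphic diffeomorphism of $(\C^n,0)$ and let $\G$ be a formal invariant curve such that $F|_\G$ is tangent to the identity of order $q+1<\infty$. There are an irreducible parametrization $\wh K(x)$ of $\G$ and $2q$ parabolic curves $\vp_j:\Delta_j\to\C^n$, $0\le j<2q$, attracting for $j$ even and repelling for $j$ odd, such that:
\begin{enumerate}[(i)]
\item Each $\vp_j$ has asymptotic expansion $\wh K$, and curves with distinct indices of the same parity are disjoint.
\item Each $\Delta_j$ contains a sector of opening greater than $\pi/q$, and $\bigcup_j\Delta_j$ is a punctured neighborhood of $0\in\C$.
\item Every holomorphic germ that vanishes on $\G$ vanishes on each $\vp_j$.
\end{enumerate}
\end{Theorem}

If $F$ itself is tangent to the identity, the hypothesis only says that $\G$ does not lie in the fixed point set of $F$.

Let us explain the terms. A formal curve $\G$ is given by a nonzero parametrization $\g(s)\in(s\C[[s]])^n$, up to reparametrization. We always take $\g$ irreducible, that is, not obtained from another parametrization by substituting a series of order greater than one. The curve is invariant if $F\circ\g=\g\circ f$ for a formal diffeomorphism $f=F|_\G$ in one variable, and we are assuming that $f(s)-s$ has order $q+1\ge2$. An attracting parabolic curve is an injective holomorphic map $\vp$ from a simply connected domain $\Delta\subset\C$ with $0\in\partial\Delta$, which tends to $0$ at $0$, satisfies $F(\vp(\Delta))\subset\vp(\Delta)$, and is such that all the orbits of $\vp^{-1}\circ F\circ\vp$ converge to $0$. Repelling curves are defined with $F^{-1}$.

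For $F$ tangent to the identity, \'Ecalle \cite{Eca} and Hakim \cite{Hak} constructed parabolic curves along non-degenerate characteristic directions, which covers the so-called Briot--Bouquet case. L\'opez-Hernanz and Sanz S\'anchez \cite{Lop-S} proved that at least one parabolic curve is asymptotic to $\G$ when $n=2$, and in higher dimension when $\G$ is ``well placed'', a sign condition on the linear part of $F$ along $\G$. The most general result so far is due to L\'opez-Hernanz, Rib\'on, Sanz S\'anchez and Vivas \cite{LRSV}, after \cite{LRRS} for $n=2$ (see also the survey \cite{Lop2}). Under the hypothesis of Theorem~\ref{Theorem1}, it gives finitely many stable manifolds that capture the orbits asymptotic to $\G$. These manifolds are constructed near the attracting directions of $F|_\G$, and they are curves only when the transverse behavior is of saddle type. Theorem~\ref{Theorem1} gives curves in all cases, and they realize $\G$ along every direction of the parameter.

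We obtain these curves by summation. It is pointed out in \cite[Section 2]{Lop-S} that multisums of $\G$ would be natural candidates for parabolic curves, and that the multisummability of $\G$ is an open question. Our main result settles it.

\begin{Theorem}\label{Theorem2}
In the situation of Theorem~\ref{Theorem1}, there are rational numbers $0<k_1<\dots<k_r=q$ and a closed countable set $\Sigma$ of directions such that $\wh K$ is $(k_1,\dots,k_r)$-summable in every direction outside $\Sigma$, and the curves $\vp_j$ are sums of $\wh K$. Every Puiseux parametrization of $\G$ is $(k_1,\dots,k_r)$-summable outside a rotation of $\Sigma$. If all the eigenvalues of $DF(0)$ have modulus one, in particular if $F$ is tangent to the identity, then $\Sigma$ is finite.
\end{Theorem}

Several cases of Theorem~\ref{Theorem2} were known. If $F$ is the time-one map of a holomorphic vector field tangent to $\G$, multisummability of $\G$ comes from Braaksma's theorem on differential equations \cite{Bra}. For the Briot--Bouquet case, see \'Ecalle \cite{Eca} and, for $n=2$, L\'opez-Hernanz \cite{Lop}. Under non-degeneracy conditions, Baldom\'a, Fontich and Mart\'{\i}n \cite{BFM} proved Gevrey estimates for the formal solutions of the invariance equation $F\circ K=K\circ R$, and under further sign conditions they realized them on sectors of opening less than $\pi/q$. We work with the same equation, which becomes $K(t+1)=F(K(t))$ in a Fatou coordinate $t$ of $R$. If the formal invariant $\rho$ of $F|_\G$ vanishes, $\wh K$ is a power series in $t^{-1/q}$. This is the setting of the multisummability theorems of Braaksma and Faber \cite{Bra-F} (see also \cite{Imm2}), and we claim no novelty for the summability in that case. For $\rho\ne0$ the expansion of $\wh K$ in $t$ involves all the powers of $\log t$, and it falls outside that setting.

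Our proof treats all values of $\rho$ at once and uses no blow-ups. In section~\ref{sec:flat} we solve difference equations in a normal form on narrow sectors. In section~\ref{sec:reduction} we reduce the invariance equation to that form; as in \cite{Lop-S,LRSV}, this rests on Turrittin's theorem applied to an infinitesimal generator. We get a solution near each direction, and neighboring solutions differ by exponentially small jumps. In section~\ref{sec:chains} we remove the jumps one level at a time. This general scheme is the one of Ramis and Sibuya \cite{Ram-S} for differential equations, and it is used in \cite{BFI} for linear difference equations. We carry it out by moving leading terms of jumps towards the ends of a sector, in a finite number of steps. At the last level, where infinitely many exponentials occur, we finish by iterating $F$ or $F^{-1}$. The last step also gives the size of the petals.

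\begin{Theorem}\label{Theorem3}
Assume moreover that all the eigenvalues of $DF(0)$ have modulus one. Put $\alpha_0=\min\{2\pi/q,\pi/k_{r-1}\}$ if $r\ge2$ and $\alpha_0=2\pi/q$ if $r=1$. For any $\alpha<\alpha_0$, the sums $\vp_j$ can be chosen so that each $\Delta_j$ contains a sector of opening $\alpha$ bisected by the corresponding attracting or repelling direction of $F|_\G$.
\end{Theorem}

Examples in section~\ref{sec:conclusion} show that neither term in $\alpha_0$ can be increased in general, and that $\Sigma$ may be infinite if an eigenvalue is off the unit circle.

We close with two remarks. The theorems apply to an iterate of $F$ whenever $F|_\G$ is not periodic and its multiplier is a root of unity. They also hold for automorphisms of singular analytic germs: such an automorphism extends to a diffeomorphism of the ambient space of a minimal embedding, and by (iii) the parabolic curves stay in the germ.

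\section{Formal invariant curves and multisummability}\label{sec:definitions}

Let $F$ and $\G$ be as in Theorem~\ref{Theorem1}. We first justify the comment made after that theorem. If $F$ is tangent to the identity, its infinitesimal generator $X$ satisfies $X\circ\g=h\g'$ for some $h\in\C[[s]]$, which is zero exactly when $\G$ consists of fixed points \cite[Section 2]{Lop-S}. Comparing orders we see that $h$ has order at least two, so $F|_\G=\exp(h\,d/ds)$ is tangent to the identity.

By the formal classification in one variable (see \cite{Ily-Y}), $F|_\G$ is formally conjugate, for some $\rho\in\C$, to the holomorphic germ
$$
R=\exp\partial,\qquad \partial=-\frac{x^{q+1}}{q(1+\rho x^q)}\frac{d}{dx}.
$$
We fix an irreducible parametrization $\wh K(x)$ of $\G$ such that $F\circ\wh K=\wh K\circ R$. The function
$$
t=x^{-q}-q\rho\log x
$$
satisfies $\partial t=1$ and $t\circ R=t+1$. Both $x$ and $t$ are taken on the Riemann surface of the logarithm. On a bounded range of arguments, $t$ is a coordinate for small $x$, with $x=t^{-1/q}(1+o(1))$, and we regard functions of $x$ as functions of $t$ without changing their name. {\em Directions will be measured in the variable $t$}: the direction $\theta\in\R$ corresponds to $\arg x=-\theta/q$. The attracting and repelling directions of $R$ are thus the even and the odd multiples of $\pi$.

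An {\em arc} is a compact interval $J\subset\R$, possibly a point. A {\em function over $J$} is a holomorphic function, possibly vector or matrix valued, on a sector $\{|t|>T,\ \arg t\in J'\}$, where $J'$ is an open interval containing $J$. Identities and estimates over $J$ are required to hold on some sector of this kind. A function is {\em moderate} if it is $O(|t|^\mu)$ for some $\mu$, {\em flat} if it is $O(|t|^{-N})$ for all $N$, and {\em small of level $\kappa$} if it is $O(\exp(-c|t|^\kappa))$ for some $c>0$. The symbol $\flat$ stands for any flat function. Asymptotic expansions are always in powers of $x$.

\begin{definition}
A {\em solution} over $J$ is a function $\vp$ over $J$ with expansion $\wh K$ such that $\vp\circ R=F\circ\vp$, that is, $\vp(t+1)=F(\vp(t))$.
\end{definition}

A {\em chain} over $[\alpha,\beta]$ consists of a subdivision $\alpha=\theta_0<\dots<\theta_l=\beta$ and functions $f_i$ over $[\theta_{i-1},\theta_i]$ with a common expansion. Its {\em jumps} are the functions $f_{i+1}-f_i$ over $\theta_i$, for $0<i<l$. Two chains {\em agree up to level $\kappa$} if the difference between a member of one and a member of the other is small of level $\kappa$ over the intersection of their arcs, whenever these meet.

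We use the definition of multisummability of Malgrange and Ramis \cite{Mal-R} (see also \cite{Ram-S,Lod}). Chains represent their quasi-functions, and the definition reads as follows.

\begin{definition}\label{def:multi}
Let $0<k_1<\dots<k_r$, put $\kappa_j=k_j/q$ and let $\nu\in\N$ satisfy $\nu k_1\ge1$. A series $\wh f(x)$ is {\em $(k_1,\dots,k_r)$-summable in the direction $d$} if there are arcs $I_0\supset I_1\supset\dots\supset I_r$ and chains $\Phi_j$ over $I_j$ with expansion $\wh f$ such that:
\begin{enumerate}[(a)]
\item $I_0$ has length $2\pi q\nu$, and the first and last members of $\Phi_0$, as functions of $x$, differ near the end direction by a function small of level $\kappa_1$.
\item For $j\ge1$, the interior of $I_j$ contains $[d-\frac{\pi}{2\kappa_j},d+\frac{\pi}{2\kappa_j}]$.
\item For $j\ge1$, the jumps of $\Phi_{j-1}$ are small of level $\kappa_j$, and $\Phi_j$ agrees with $\Phi_{j-1}$ up to level $\kappa_j$.
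\item $\Phi_r$ is a single function, called the {\em sum} of $\wh f$ in the direction $d$.
\end{enumerate}
\end{definition}

The integer $\nu$ accounts for the usual ramification $x^{1/\nu}$, which is needed when $k_1\le1/2$. By \cite{Mal-R}, the germ of the sum depends only on $\wh f$ and $d$.

Recall that a Puiseux parametrization of $\G$ is an irreducible one of the form $\g(s)=(s^e,\g_2(s),\dots,\g_n(s))$ in some analytic coordinates. We have $\wh K=\g\circ\wh s$ with $\wh s(x)=ax+\cdots$ and $a\ne0$. If $\vp$ has expansion $\wh K$, we denote by $s_\vp$ the $e$-th root of its first component that has expansion $\wh s$.

\begin{lemma}\label{lm:sums}
Suppose that $\wh K$ is $(k_1,\dots,k_r)$-summable in a direction, with sum $\vp$. Then $\g$ is $(k_1,\dots,k_r)$-summable in the image of that direction by $x\mapsto ax$. If $g$ is a holomorphic germ with $g\circ\wh K=0$, then $g\circ\vp=0$.
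\end{lemma}

\begin{proof}
Replace each member $f$ of the chains $\Phi_j$ by $f\circ s_f^{-1}$, which has expansion $\g$. Suppose that $f-f^*$ is small of some level. Then so is $s_f-s_{f^*}$. Since $ds_f/dx\to a$ and $df/dx$ is bounded, so are $s_f^{-1}-s_{f^*}^{-1}$ and $f\circ s_f^{-1}-f^*\circ s_{f^*}^{-1}$. This proves the first claim. For the second, the chains $g\circ\Phi_j$ show that $g\circ\vp$ is the sum of the zero series.
\end{proof}

We call $I=[\alpha,\beta]$ a {\em petal arc of index $j\in\Z$} if $(j-1)\pi<\alpha<j\pi<\beta<(j+1)\pi$. For such an arc we put
$$
U(I,T)=Te^{ij\pi}+\{\zeta\ne0:\alpha<\arg\zeta<\beta\}.
$$

\begin{lemma}\label{lm:petal}
Let $\vp$ be a solution over a petal arc $I$ of index $j$. For large $T$, the function $\vp$ defines a parabolic curve on $\Delta=x(U(I,T))\subset\C$, attracting if $j$ is even and repelling if $j$ is odd. For large $T$, two such curves with distinct indices of the same parity in $\{0,\dots,2q-1\}$ are disjoint.
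\end{lemma}

\begin{proof}
Since $\beta-\alpha<2\pi$, the map $x$ is injective on $U(I,T)$ for large $T$. This domain is simply connected and is mapped into itself by $t\mapsto t+(-1)^j$. It remains to prove injectivity of $\vp$ and disjointness.

Let $\vp,\psi$ be solutions and suppose that $\vp(x_m)=\psi(x'_m)$, where $x_m,x'_m\to0$ in the respective domains. Along a subsequence, $s_\psi(x'_m)=\xi s_\vp(x_m)$ for a fixed $\xi$ with $\xi^e=1$. Comparing expansions we get $\g(\xi s)=\g(s)$, so $\xi=1$ by irreducibility. Hence $x'_m/x_m\to1$. This is impossible for distinct indices of the same parity, because the arcs are then disjoint modulo $2\pi q$. If $\vp=\psi$, then $ds_\vp/dx$ tends to $a$ uniformly on the segments $[x_m,x'_m]$, so $s_\vp(x'_m)=s_\vp(x_m)$ forces $x'_m=x_m$ for large $m$.
\end{proof}

\section{Flat solutions of difference equations in normal form}\label{sec:flat}

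In this section we fix an integer $\nu\ge1$ and functions $Q_1,\dots,Q_n$ of the form
\begin{equation}\label{eq:Q}
Q_j=\lambda_jt+\sum_{0<l<\nu q}c_{jl}\,x^{-l/\nu},\qquad \lambda_j,c_{jl}\in\C.
\end{equation}
Put $\QQ=\diag(Q_1,\dots,Q_n)$ and $Q_0=0$. The {\em exponents} are the functions $Q_j+2\pi imt$ with $0\le j\le n$ and $m\in\Z$. A nonzero difference $P$ of two exponents satisfies
$$
P(t)=at^\kappa(1+o(1)),\qquad P'(t)=\kappa at^{\kappa-1}(1+o(1))
$$
over any arc, with $a\ne0$ and $0<\kappa\le1$. We call $\kappa$ the {\em level} of $P$. We say that $P$ {\em decays at $\theta$} if $\Real(ae^{i\kappa\theta})<0$, and that $\theta$ is a {\em Stokes direction} of $P$ if $\Real(ae^{i\kappa\theta})=0$. A direction is {\em generic} if it is not a Stokes direction of any such $P$.

Only finitely many differences have level less than one. The Stokes directions of those of level one accumulate at most at $\pi\Z$, which is the set of Stokes directions of $2\pi it$. So the non-generic directions form a closed countable set containing $\pi\Z$.

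\begin{definition}
An arc $J=[\theta_*-\eta,\theta_*+\eta]$ with $0<\eta<1/10$ is {\em good} if its endpoints are generic and every nonzero difference of exponents without Stokes directions in $J$ has none in $[\theta_*-\eta/\kappa,\theta_*+\eta/\kappa]$, where $\kappa$ is its level.
\end{definition}

The last condition is empty for $\kappa=1$. Hence every direction is the center of arbitrarily short good arcs, and a good arc remains good if $\eta$ is slightly increased. Every nondegenerate arc with generic endpoints can be subdivided into good arcs: take a short good arc centered at each of the finitely many Stokes directions of level less than one in it, and cut the rest at generic points into short enough pieces.

\begin{theorem}\label{th:flat}
Let $J$ be a good arc, $Q$ an exponent and $\PP=\QQ-QI$. Let $\mu\ge0$ and let $g(t,u)\in\C^n$ be holomorphic for $t$ in a sector around $J$ and $\|u\|<|t|^{-\mu}$. Assume that $g(t,0)$ and $D_ug(t,0)$ are flat and that $D^2_ug=O(|t|^\mu)$. Then the equation
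\begin{equation}\label{eq:normal}
u(t+1)=e^{\PP(t+1)-\PP(t)}\bigl(u(t)+g(t,u(t))\bigr)
\end{equation}
is satisfied by a flat function $u$ over $J$.
\end{theorem}

For a good arc $J=[\theta_*-\eta,\theta_*+\eta]$ and $T>0$ put
$$
t_0=Te^{i\theta_*},\qquad \Omega=t_0+\{\zeta\ne0:|\arg\zeta-\theta_*|<\eta\}.
$$
Let $\mc B_N$ be the Banach space of holomorphic functions on $\Omega$ with finite norm $\|g\|_N=\sup|t|^N|g(t)|$. The theorem will follow from a linear statement.

\begin{proposition}\label{pro:linear}
Let $P$ be a difference of exponents. For large $T$ there is a linear operator $S:\mc B_2\to\mc B_1$ such that $u=Sg$ satisfies
$$
e^{P(t)-P(t+1)}u(t+1)-u(t)=g(t)\quad\mbox{whenever }t,t+1\in\Omega,
$$
and $\|Sg\|_{N-1}\le C_N\|g\|_N$ for all $N\ge2$, with $C_N$ independent of $T$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:flat}]
Enlarge $J$ slightly, and let $S$ act on the $j$-th component as the operator given by Proposition~\ref{pro:linear} for $Q_j-Q$. Put $N=\mu+2$. If $\|u\|\le|t|^{-N}$ then $\|D_ug(t,u)\|\le C|t|^{-2}$. Since $|t|\ge T$ on $\Omega$, for $u,u^*$ in the closed unit ball of $\mc B_N^n$ we have
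$$
\|g(\cdot,u)-g(\cdot,u^*)\|_{N+1}\le CT^{-1}\|u-u^*\|_N .
$$
Moreover $\|g(\cdot,0)\|_{N+1}\to0$ as $T\to\infty$. So for large $T$ the map $u\mapsto Sg(\cdot,u)$ is a contraction of that ball, and its fixed point satisfies (\ref{eq:normal}). If the fixed point belongs to $\mc B_{N'}^n$ with $N'\ge N$, then $g(\cdot,u)\in\mc B_{N'+2}^n$ and hence $u\in\mc B_{N'+1}^n$. Thus $u$ is flat. Finally, $\Omega$ contains a sector around the original arc.
\end{proof}

We now prove Proposition~\ref{pro:linear}, using the periodic Cauchy kernels that are classical in the theory of difference equations (see \cite{Imm}). Below, the positive constants $c,C,C_N$ do not depend on $T$.

\strut

{\em A weight at the vertex.-} Put $\sigma=\min|\sin(\theta_*\pm\eta)|>0$. If $J$ meets $\pi\Z$, put $\ell=\chi=1$. Otherwise put
$$
\ell(t)=\min\{1,|t-t_0|\},\qquad \chi(t)=\bigl(1-e^{\pm2\pi i(t-t_0)}\bigr)^{1/2},
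$$
where $\pm$ is the sign of $\sin\theta_*$ and the root is the principal one. In this second case $\pm\Imag(t-t_0)\ge\sigma|t-t_0|$ on $\Omega$. So in both cases $\chi$ is holomorphic and $1$-periodic on $\Omega$, and $c\,\ell\le|\chi|^2\le C\ell$.

When $s$ moves in $\Omega$ along a line with direction in $J$, both $|s|$ and $|s-t_0|$ increase at a rate at least $\cos2\eta$. In particular, the integral of $\ell^{-1/2}$ over the part of such a line where $\ell<1$ is bounded by a constant.

\strut

{\em Choice of paths.-} We claim that for every difference $P$ of exponents and large $T$ there are paths $L(b)$ ending at $b\in\Omega$ such that
\begin{equation}\label{eq:paths}
\int_{L(b)}\bigl|e^{P(b)-P(s)}\bigr|\,|s|^{-N}\ell(s)^{-1/2}|ds|\le C_N|b|^{1-N}\qquad(N\ge2).
\end{equation}
These paths are either all half-lines parallel to a fixed side of $\Omega$, or all segments $[t_0,b]$.

If $P=0$, half-lines parallel to either side will do. Otherwise let $\psi\in[-\pi,\pi]$ be the argument of $ae^{i\kappa\theta_*}$. We assume $\psi\ge0$, the other case being symmetric. The derivative of $\Real P$ at $s$ in the direction $\omega$ equals $\kappa|a||s|^{\kappa-1}(\cos\Psi+o(1))$, where
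$$
\Psi=\psi+(\omega-\theta_*)-(1-\kappa)(\arg s-\theta_*).
$$
Since the endpoints of $J$ are generic, $\psi\ne\pi/2+\kappa\eta$.

If $\psi<\pi/2+\kappa\eta$, take the half-line $b+e^{i\omega}\R_+$ with $\omega=\theta_*-\eta$. Then $\Psi\in[\psi-2\eta,\psi-\kappa\eta]\subset(-\pi/2,\pi/2)$. So $|e^{P(b)-P(s)}|\le1$ on the half-line, and (\ref{eq:paths}) follows.

If $\psi>\pi/2+\kappa\eta$, then $P$ has no Stokes direction in $J$. As $J$ is good, $\psi>\pi/2+\eta$. Take $L(b)=[t_0,b]$ and let $\omega$ be its direction. On this segment $\arg s$ lies between $\theta_*$ and $\omega$, so $|\Psi-\psi|\le\eta$ and $\cos\Psi\le-c$. Therefore $\Real(P(b)-P(s))\le-c|b|^{\kappa-1}|b-s|$. Treating separately $|s|\ge|b|/2$ and $|s|<|b|/2$, we get $|e^{P(b)-P(s)}||s|^{-N}\le C_N|b|^{-N}$, which again gives (\ref{eq:paths}).

\strut

{\em The operator.-} Fix an integer $M$, independent of $T$, with $2\pi M\sigma\ge1+\sup_\Omega|P'|$. For $|m|<M$, put $k_m(\zeta)=e^{2\pi im\zeta}$ and let $L_m(b)$ be the path chosen above for $P+2\pi imt$. Put also
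$$
k_\pm(\zeta)=\frac{e^{\pm2\pi iM\zeta}}{1-e^{\pm2\pi i\zeta}}.
$$
If a side of $\Omega$ points downwards, fix one and let $L_+(b)$ be the half-line parallel to it that ends at $b$. Otherwise let $L_+(b)=[t_0,b]$. Define $L_-(b)$ in the same way with ``upwards''. Then
\begin{equation}\label{eq:slope}
\pm\Imag(b-s)\ge\sigma|b-s|\qquad\mbox{for }s\in L_\pm(b).
\end{equation}
Let $\iota$ run over the integers $m$ with $|m|<M$ and the two signs. Summing the geometric progression shows that $\sum_\iota k_\iota=0$.

Given $g\in\mc B_2$, put $h=e^{-P}g/\chi$. For $t,b\in\Omega$ with $b-t\in\R\setminus\Z$, define
$$
V(t,b)=\sum_\iota\int_{L_\iota(b)}k_\iota(t-s)h(s)\,ds .
$$
The integrals converge by (\ref{eq:paths}), (\ref{eq:slope}) and the choice of $M$. By Cauchy's theorem each of them is, as a function of $b$, a primitive of its integrand. Since $\sum k_\iota=0$, the function $V$ is locally constant in $b$.

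Let $b$ pass from the left of $t$ to its right. The path $L_+$ is then prolonged by a half-circle below $t$, and $L_-$ by a half-circle above $t$. The residue of $k_\pm(t-s)$ at $s=t$ is $\pm1/(2\pi i)$, so $V$ increases by $h(t)$. We may therefore define
$$
v(t)=\begin{cases}V(t,b)&\mbox{for any }b\in\Omega\cap(t-1,t),\\ V(t,b)-h(t)&\mbox{for any }b\in\Omega\cap(t,t+1).\end{cases}
$$
The function $v$ is holomorphic: when $t$ varies slightly, the identity $\sum k_\iota=0$ allows us to keep $b$ and the paths fixed. If $t,t+1\in\Omega$, we take $b=t+1/2$ and use the periodicity of the kernels to get $v(t+1)-v(t)=h(t)$. Hence $Sg=\chi e^Pv$ satisfies the required equation.

\strut

{\em The estimate.-} The horizontal chord of $\Omega$ through $t$ has length at least $c\,\ell(t)$. So we can choose $b$ on it with $c\,\ell(t)\le|b-t|\le1/2$, for a smaller $c$. The term $-h(t)$, if present, contributes $-g(t)$ to $Sg(t)$. By (\ref{eq:paths}), the terms with $|m|<M$ contribute at most $C_N\|g\|_N|t|^{1-N}$.

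Let $s\in L_\pm(b)$ and $\tau=|s-b|$. By (\ref{eq:slope}), and because $\ell$ is $1$-Lipschitz,
$$
\dist(s,t+\Z)\ge\sigma\max\{\tau,|b-t|\}\ge c\max\{\ell(s),\ell(t)\}.
$$
Hence $|k_\pm(t-s)|\le Ce^{-2\pi M\sigma\tau}/\max\{\ell(s),\ell(t)\}$. Also $|s|^{-N}\le(2+\tau)^N|t|^{-N}$. So the two remaining terms are bounded by
$$
C\|g\|_N|t|^{-N}\int_{L_\pm(b)}e^{-\tau}(2+\tau)^N\,\frac{\ell(t)^{1/2}\ell(s)^{-1/2}}{\max\{\ell(s),\ell(t)\}}\,|ds| .
$$
Where $\ell(s)=1$ the fraction is at most $1$. Its integral over the rest of the path is at most a constant times
$$
\int_0^\infty\frac{\ell(t)^{1/2}y^{-1/2}}{\max\{y,\ell(t)\}}\,dy=4 .
$$
This completes the proof of Proposition~\ref{pro:linear}.\qed

\section{Reduction to normal form and local solutions}\label{sec:reduction}

We return to the pair $(F,\G)$ and put $\wh A=DF\circ\wh K\in\GL_n(\C[[x]])$. We need the following classical result (see \cite{Tur} or \cite[Section 19]{Was}).

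\begin{theorem}[Turrittin]\label{th:turrittin}
A system $x^{q+1}Y'=B(x)Y$ with $B\in\mc M_n(\C[[x]])$ has, for some $\nu\ge1$, a formal fundamental matrix $\wh Hx^Ce^{D}$. Here $\wh H\in\GL_n(\C((x^{1/\nu})))$, the matrix $D$ is diagonal and its entries are linear combinations of the $x^{-l/\nu}$ with $0<l\le\nu q$, and $C$ is a constant matrix commuting with $D$.
\end{theorem}

\begin{proposition}\label{pro:reduction}
There are functions $Q_1,\dots,Q_n$ as in (\ref{eq:Q}), where each $e^{\lambda_j}$ is an eigenvalue of $DF(0)$, with the following property. Over any arc there is a matrix $G$, with $G$ and $G^{-1}$ moderate, such that the matrix
$$
\wt G(t)=G(t+1)e^{\QQ(t+1)-\QQ(t)}
$$
satisfies $AG=\wt G+\flat$ for every matrix $A$ over a subarc with expansion $\wh A$.
\end{proposition}

\begin{proof}
Consider the operator $\mc TW=\wh A^{-1}\cdot(W\circ R)$ on $\C[[x]]^n$. It acts on each space of jets $(\C[x]/x^N)^n$, where its eigenvalues are those of $\wh A(0)^{-1}$. Fix a logarithm of each eigenvalue $\mu$. On the corresponding generalized eigenspace put $\mc T^z=\mu^z\exp(z\log(\mc T/\mu))$ for $z\in\C$, the last logarithm being a finite sum. These definitions are compatible as $N$ varies, and they give a one-parameter group on $\C[[x]]^n$.

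Let $R^z=\exp(z\partial)$. We claim that $\mc T^z(fW)=(f\circ R^z)\,\mc T^zW$ for $f\in\C[[x]]$. It is enough to check this on jets, with $W$ in the generalized eigenspace of $\mu$. The identity holds for $z\in\N$, and its right-hand side is $\mu^z$ times a polynomial in $z$. Taking finite differences, we see that $fW$ lies in the same generalized eigenspace. So the left-hand side has the same form, and the claim follows.

Thus $\mc T^zW=M_z\cdot(W\circ R^z)$, where the coefficients of $M_z\in\GL_n(\C[[x]])$ are entire in $z$, $M_0=I$ and $M_1=\wh A^{-1}$. The group law gives $\frac{d}{dz}M_z=-M_z\cdot(B\circ R^z)$ for some $B\in\mc M_n(\C[[x]])$.

Apply Theorem~\ref{th:turrittin} to the system $\partial Y=BY$. In $D$, replace each term $\lambda_jx^{-q}$ by $\lambda_jt+q\rho\lambda_j\log x$ and absorb the logarithms in $x^C$. The fundamental matrix becomes $\wh HE$, where $E=x^Ce^{\QQ}$, the $Q_j$ are as in (\ref{eq:Q}) and $C$ commutes with $\QQ$. We have $\partial E=\Lambda E$, where $\Lambda$ is holomorphic in $x^{1/\nu}$ with $\Lambda(0)=\diag(\lambda_j)$, and
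$$
\partial\wh H+\wh H\Lambda=B\wh H .
$$
The matrix $E_z=(E\circ R^z)E^{-1}$ satisfies $\frac{d}{dz}E_z=(\Lambda\circ R^z)E_z$ and $E_0=I$, so it is holomorphic in $x^{1/\nu}$. These identities show that the formal series $M_z\cdot(\wh H\circ R^z)\cdot E_z$ has zero derivative in $z$. Comparing $z=0$ and $z=1$,
\begin{equation}\label{eq:gauge}
(\wh H\circ R)\,E_1=\wh A\,\wh H .
\end{equation}

Group together the indices with the same $Q_j$. Then $E_1$ is block diagonal, and its blocks have constant terms $e^{\lambda_j}I$. The terms of lowest order in the corresponding group of columns of (\ref{eq:gauge}) show that $e^{\lambda_j}$ is an eigenvalue of $\wh A(0)=DF(0)$.

Finally, by the Borel--Ritt theorem there is a matrix $H$ over the given arc with expansion $\wh H$. Put $G=Hx^C$. Then $AG-\wt G=(AH-(H\circ R)E_1)x^C$, which is flat by (\ref{eq:gauge}).
\end{proof}

From now on, the exponents are those associated with these functions $Q_j$, and $G$ is fixed over an arc containing all the directions under consideration. Let $e_1,\dots,e_n$ be the standard basis of $\C^n$. For an exponent $Q$, let $V_Q$ be the span of the $e_j$ such that $Q_j-Q\in2\pi i\Z t$.

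\begin{proposition}\label{pro:local}
Let $J$ be a good arc.
\begin{enumerate}[(a)]
\item There is a solution over $J$.
\item Let $\vp$ be a solution over $J$, let $Q$ be an exponent that decays at every point of $J$, and let $v\in V_Q$. Then there is a solution over $J$ of the form $\vp+e^Q(Gv+\flat)$.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (a), put $Q=0$ and let $f$ be any function over $J$ with expansion $\wh K$. In case (b), put $f=\vp+e^QGv$. In both cases
\begin{equation}\label{eq:defect}
F(f(t))-f(t+1)=e^{Q(t)}\flat .
\end{equation}
In case (a) this holds because $F\circ\wh K=\wh K\circ R$. In case (b) we have $e^{Q(t+1)}G(t+1)v=e^{Q(t)}\wt G(t)v$, so the left-hand side equals $e^Q(DF(\vp)G-\wt G)v+O(\|e^QGv\|^2)$, and $e^Q$ is flat.

The function $f+e^QGu$ satisfies the invariance equation if and only if $u$ satisfies (\ref{eq:normal}) with
$$
g(t,u)=e^{-Q(t)}\wt G(t)^{-1}\Bigl[F\bigl(f(t)+e^{Q(t)}G(t)u\bigr)-f(t+1)\Bigr]-u .
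$$
Here $g(t,0)$ is flat by (\ref{eq:defect}), and $D_ug(t,0)=\wt G^{-1}(DF(f)G-\wt G)$ is flat by Proposition~\ref{pro:reduction}. As $e^Q$ is bounded and $G,\wt G^{-1}$ are moderate, the other hypotheses of Theorem~\ref{th:flat} hold for large $\mu$. That theorem provides a flat $u$.
\end{proof}

We say that an exponent $Q$ {\em dominates} another exponent $Q^*$ at $\theta$ if $Q^*-Q$ decays at $\theta$. At a generic direction this is a strict total order.

\begin{proposition}\label{pro:leading}
Let $\vp\ne\psi$ be solutions over a generic direction $\theta$. There are an exponent $Q$ decaying at $\theta$ and a nonzero $v\in V_Q$ such that $\psi-\vp=e^Q(Gv+\flat)$.
\end{proposition}

\begin{proof}
The difference $\delta=\psi-\vp$ satisfies $\delta(t+1)=A(t)\delta(t)$, where $A=\int_0^1DF(\vp+z\delta)\,dz$ has expansion $\wh A$. Take a short good arc centered at $\theta$. A function $e^{Q_j}G(e_j+u)$ satisfies the same linear equation if and only if $u$ satisfies (\ref{eq:normal}) with $Q=Q_j$ and $g=(\wt G^{-1}AG-I)(e_j+u)$. By Theorem~\ref{th:flat}, the linear equation has a fundamental matrix $G(I+\flat)e^{\QQ}$. Therefore
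\begin{equation}\label{eq:delta}
\delta=\sum_{j=1}^np_j\,e^{Q_j}G(e_j+\flat),
\end{equation}
where the functions $p_j$ are $1$-periodic and $O(e^{C|t|})$.

Since $\theta\notin\pi\Z$, each $p_j$ extends by periodicity to an upper or lower half-plane, where it grows at most exponentially in $|\Imag t|$. So it is a meromorphic germ in the small variable $e^{\pm2\pi it}$. Hence either $p_j=0$ or $p_j=c_je^{2\pi im_jt}(1+\flat)$, with $c_j\ne0$ and $m_j\in\Z$. Let $Q$ be the dominant one among the exponents $Q_j+2\pi im_jt$ with $p_j\ne0$, and let $v$ be the sum of the corresponding $c_je_j$. Then $\delta=e^Q(Gv+\flat)$. As $\delta$ is flat and $G^{-1}$ is moderate, $e^Q$ is flat. Since $\theta$ is generic, $Q$ decays at $\theta$.
\end{proof}

We call $Q$ the {\em leading exponent} of $\psi-\vp$. It is unique, because $\|\psi-\vp\|$ and $|e^Q|$ agree up to moderate factors. For the same reason, $\psi-\vp$ is small of level $\kappa$ if and only if the level of $Q$ is at least $\kappa$.

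\section{Chains of solutions}\label{sec:chains}

Let $\kappa_1<\dots<\kappa_r=1$ be the levels of the nonzero exponents and put $k_j=q\kappa_j$. By (\ref{eq:Q}), each $\nu k_j$ is a positive integer. We call a direction $\theta$ {\em singular} if $ae^{i\kappa\theta}$ is real and negative for some nonzero exponent $Q=at^\kappa(1+o(1))$.

The singular directions of $\pm2\pi it$ form the set $\pi/2+\pi\Z$, and those of the other exponents can accumulate only there. So the set of singular directions is closed and countable. It is invariant under translation by $2\pi q\nu$, as is the set of generic directions. If the eigenvalues of $DF(0)$ have modulus one, then all the $\lambda_j$ are purely imaginary. In that case the exponents of level one contribute only $\pi/2+\pi\Z$, and the set of singular directions is locally finite.

By a {\em chain of solutions} we mean a chain whose members are solutions and whose subdivision points, including the endpoints, are generic. It can be refined, or restricted to a subarc, at any generic points.

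\begin{proposition}\label{pro:push}
Let $d$ be a non-singular direction and let $\kappa=\kappa_j$. Choose $0<\eps<\pi/4$ such that $[d-\eps/\kappa,d+\eps/\kappa]$ contains no singular direction. Let $\Phi$ be a chain of solutions over an arc
$$
I\subset\{\theta:\kappa|\theta-d|<\pi/2+\eps\}
$$
whose jumps are small of level $\kappa$. Then $\Phi$ agrees up to level $\kappa$ with a chain of solutions over $I$ whose jumps are
\begin{enumerate}[(a)]
\item small of level $\kappa_{j+1}$, if $j<r$;
\item $O(e^{-c|t|})$ for a prescribed $c>0$, if $j=r$.
\end{enumerate}
\end{proposition}

\begin{proof}
Refine the subdivision $\theta_0<\dots<\theta_l$ so that all its arcs are good. It will remain fixed. Let $\vp_i$ be the members of the chain and $\delta_i=\vp_{i+1}-\vp_i$ its jumps.

\strut

{\em A monotone weight.-} The function $h(\theta)=\cos(\kappa|\theta-d|-\eps)$ is positive on $I$. For an exponent $Q=at^\kappa(1+o(1))$ of level $\kappa$ put
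$$
w_Q(\theta)=-\frac{\Real(ae^{i\kappa\theta})}{h(\theta)} .
$$
We claim that if $Q$ decays at $\theta_i$, then $w_Q$ increases strictly as $\theta$ moves from $\theta_i$ to one of the two endpoints of $I$. In particular, $Q$ decays all the way to that endpoint.

Use the variable $y=\kappa(\theta-d)$, and let $y_i$ correspond to $\theta_i$. We can write $-\Real(ae^{i\kappa\theta})=|a|\cos(y-y_Q)$ with $|y_i-y_Q|<\pi/2$. The direction $d+y_Q/\kappa$ is singular, so $\eps<|y_Q|<\pi+\eps$. Suppose that $y_Q>0$. We have
$$
\frac{d}{dy}\,\frac{\cos(y-y_Q)}{\cos(y\mp\eps)}=\frac{\sin(y_Q\mp\eps)}{\cos^2(y\mp\eps)} .
$$
Since $0<y_Q-\eps<\pi$, the weight is strictly increasing for $y\ge0$. If $y_i<0$, then $y_Q<\pi/2$, so $\sin(y_Q+\eps)>0$ and the weight is also strictly increasing for $y\le0$. Thus the claim holds with the right endpoint. By symmetry, it holds with the left endpoint if $y_Q<0$.

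\strut

{\em An order on leading terms.-} Consider the pairs $(i,Q)$, where $0<i<l$ and $Q$ is an exponent of level $\kappa$ that decays at $\theta_i$. We order them first by the weight $w_Q(\theta_i)>0$, then by $i$, and finally by dominance at $\theta_i$, the dominant exponent coming first. If $(i,Q)$ and $(i,Q^*)$ are pairs and $Q$ dominates $Q^*$ at $\theta_i$, then $w_Q(\theta_i)\le w_{Q^*}(\theta_i)$, and hence $(i,Q)<(i,Q^*)$.

If $\kappa<1$, there are finitely many pairs. If $\kappa=1$, there are finitely many pairs of weight below any given bound. Indeed, adding $2\pi imt$ to $Q$ adds $2\pi m\sin\theta_i/h(\theta_i)$ to its weight, and $\sin\theta_i\neq0$.

\strut

{\em Moving a jump.-} Say that a pair $(i,Q)$ {\em occurs} in the chain if $\delta_i\ne0$ and $Q$ is its leading exponent. Suppose that some pair occurs, and let $(i,Q)$ be the smallest one. Write $\delta_i=e^Q(Gv+\flat)$ as in Proposition~\ref{pro:leading}.

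Assume that $w_Q$ increases towards the right endpoint. Then $Q$ decays on $[\theta_i,\theta_{i+1}]$. By Proposition~\ref{pro:local}~(b) we can replace $\vp_{i+1}$ by a solution
$$
\vp_{i+1}-e^Q(Gv+\flat).
$$
The new chain agrees with the old one up to level $\kappa$, and its jumps are still small of level $\kappa$. We check that every pair occurring in it is greater than $(i,Q)$. At most two jumps have changed.

The new jump at $\theta_i$ is $e^Q\flat$. So it is zero or its leading exponent is dominated by $Q$, as required.

If $i+1<l$, the new jump at $\theta_{i+1}$ is $\delta_{i+1}+e^Q(Gv+\flat)$. Let $Q^*$ be the dominant one, at $\theta_{i+1}$, of $Q$ and the leading exponent of $\delta_{i+1}$, with $Q^*=Q$ if $\delta_{i+1}=0$. It has level $\kappa$, because $Q$ dominates every decaying exponent of higher level. We have $(i+1,Q^*)>(i,Q)$: by the monotonicity of $w_Q$ if $Q^*=Q$, and by the minimality of $(i,Q)$ otherwise. The new jump is zero, or its leading exponent is equal to $Q^*$ or dominated by it. So a pair occurring at $\theta_{i+1}$ is again greater than $(i,Q)$.

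If $w_Q$ increases towards the left endpoint, we replace $\vp_i$ by a solution $\vp_i+e^Q(Gv+\flat)$ and argue in the same way.

\strut

{\em End of the proof.-} We repeat this operation as long as some pair occurs. The smallest occurring pair increases strictly at each step. If $j<r$, no pair occurs after finitely many steps. All the leading exponents then have level at least $\kappa_{j+1}$, which proves (a). If $j=r$, after finitely many steps every occurring pair has weight greater than $c/\min_Ih$, which proves (b).
\end{proof}

The remaining jumps of level one are removed by the dynamics.

\begin{proposition}\label{pro:shadow}
Let $I$ be a petal arc. There is $c_0\ge0$ such that any chain of solutions over $I$ whose jumps are $O(e^{-c|t|})$ with $c>c_0$ agrees up to level one with a single solution over $I$. If all the eigenvalues of $DF(0)$ have modulus one, we can take $c_0=0$.
\end{proposition}

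\begin{proof}
We assume that the index $j$ of $I$ is even. For odd index, exchange $F^{-1}$ with $F$ and $t+1$ with $t-1$. Take a petal arc $I'$ containing $I$ in its interior. There is $\sigma>0$ such that $|t+m|\ge\sigma(|t|+m)$ for $\arg t\in I'$ and $m\ge0$. Let $c_0\ge0$ be the least number such that the spectral radius of $DF(0)^{-1}$ is at most $e^{\sigma c_0}$. Given $c>c_0$, there are $L<c\sigma$ and a norm on $\C^n$ for which $F^{-1}$ is $e^L$-Lipschitz on a ball $\mathbb B$ centered at $0$.

Shrink $I'$ if necessary and put $U=U(I',T)$ with $T$ large, so that $U+1\subset U$. Define a piecewise holomorphic function $\psi_0$ on $U$ by $\psi_0=\vp_i$ for $\theta_{i-1}\le\arg t<\theta_i$, using the first and the last member of the chain for the remaining directions. The difference $F^{-1}(\psi_0(t+1))-\psi_0(t)$ vanishes unless $t$ and $t+1$ lie in adjacent pieces, in which case it is a jump up to sign. So its norm is at most $Ce^{-c|t|}$.

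Put $\psi_{m+1}(t)=F^{-1}(\psi_m(t+1))$. By induction on $m$, these functions are defined on $U$, take values in $\mathbb B$, and satisfy
$$
\|\psi_{m+1}(t)-\psi_m(t)\|\le Ce^{Lm}e^{-c|t+m|}\le Ce^{-c\sigma|t|}e^{-(c\sigma-L)m}.
$$
Indeed, each inequality follows from the previous one at $t+1$ by the Lipschitz property, and the sum of these bounds keeps the values in $\mathbb B$ when $T$ is large.

So $\psi_m$ converges uniformly to a function $\vp$ with $\vp(t+1)=F(\vp(t))$ and $\vp-\psi_0=O(e^{-c\sigma|t|})$. It remains to see that $\vp$ is holomorphic. The direction $j\pi$ is not generic, so it is interior to an arc $[\theta_{i-1},\theta_i]$ of the subdivision. On any compact subset of $U$ we then have $\psi_m(t)=F^{-m}(\vp_i(t+m))$ for large $m$, and these functions are holomorphic.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We can now prove the results of the introduction. They follow from this more precise statement.

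\begin{theorem}\label{th:final}
The series $\wh K$ is $(k_1,\dots,k_r)$-summable in every non-singular direction $d$. Its sum is a solution over a petal arc whose interior contains $[d-\pi/2,d+\pi/2]$.
\end{theorem}

\begin{proof}
Choose arcs $I_0\supset I_1\supset\dots\supset I_r$ with generic endpoints as follows. The arc $I_0$ has length $2\pi q\nu\ge2\pi/\kappa_1$. For $j\ge1$, the arc $I_j$ is a neighborhood of $[d-\frac{\pi}{2\kappa_j},d+\frac{\pi}{2\kappa_j}]$, small enough for Proposition~\ref{pro:push} to apply. Since $d\notin\pi/2+\pi\Z$, we may assume that $I_r$ is a petal arc.

Subdivide $I_0$ into good arcs and take a solution over each of them, by Proposition~\ref{pro:local}~(a). This gives a chain $\Phi_0$. By Proposition~\ref{pro:leading}, its jumps are small of level $\kappa_1$. The equation $\vp\circ R=F\circ\vp$ and the series $\wh K$ do not depend on the determination of $\log x$. So the first member of $\Phi_0$, as a function of $x$, is also a solution over the right endpoint of $I_0$. The same proposition then gives condition (a) of Definition~\ref{def:multi}.

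For $j=1,\dots,r-1$, let $\Phi_j$ be the chain obtained by applying Proposition~\ref{pro:push}~(a) to the restriction of $\Phi_{j-1}$ to $I_j$. Next, apply Proposition~\ref{pro:push}~(b) to the restriction of $\Phi_{r-1}$ to $I_r$, with $c$ greater than the constant $c_0$ of Proposition~\ref{pro:shadow}. The latter proposition gives a single solution $\Phi_r$ over $I_r$ that agrees with $\Phi_{r-1}$ up to level one. The chains $\Phi_0,\dots,\Phi_r$ satisfy Definition~\ref{def:multi}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{Theorem1} and~\ref{Theorem2}]
Let $\Sigma$ be the image of the set of singular directions under $\theta\mapsto-\theta/q\in\R/2\pi\Z$. By the remarks at the beginning of section~\ref{sec:chains}, it is closed and countable, and it is finite if the eigenvalues of $DF(0)$ have modulus one. The summability statements follow from Theorem~\ref{th:final} and Lemma~\ref{lm:sums}.

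Choose $d\in(0,\pi/2)$ such that no $d+j\pi$ is singular, and let $\vp_j$ be the sum of $\wh K$ in the direction $d+j\pi$, for $0\le j<2q$. It is a solution over a petal arc of index $j$, so Lemma~\ref{lm:petal} gives parabolic curves satisfying (i). The interior of that arc contains $[d+j\pi-\pi/2,d+j\pi+\pi/2]$. These $2q$ intervals cover an interval of length $2\pi q$, which is a full turn in $x$, and (ii) follows. Property (iii) is part of Lemma~\ref{lm:sums}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Theorem3}]
Note that $\pi<q\alpha_0\le2\pi$. Take a petal arc $I=[j\pi-b,j\pi+b]$ with generic endpoints and $\max\{\pi,q\alpha\}<2b<q\alpha_0$. Let $d$ be a non-singular direction close to $j\pi$. Then the interior of $I$ contains $[d-\pi/2,d+\pi/2]$, and in the proof of Theorem~\ref{th:final} we can take $I_{r-1}\supset I$. The jumps of $\Phi_{r-1}$ are small of level one and $c_0=0$, so Proposition~\ref{pro:shadow} applies directly to the restriction of $\Phi_{r-1}$ to $I$. The resulting solution over $I$ is the sum of $\wh K$ in the direction $d$, by Definition~\ref{def:multi} with $I_r=I$. We conclude by Lemmas~\ref{lm:sums} and~\ref{lm:petal} as before.
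\end{proof}

\begin{remark}
We end with the examples announced in the introduction. In all of them $\rho=0$, $t=x^{-q}$ and $\wh K=(x,\wh y(x))$. The first component $\xi$ of a solution over the direction $0$ equals $x$, because $\xi^{-q}-t$ is periodic and flat. So such a solution is a graph $(x,y(x))$.

(a) {\em The bound $2\pi/q$.} Let $F(x,y)=(R(x),y+x^{2q})$. The only solution over the direction $0$ is given by $y=-\sum_{m\ge0}(t+m)^{-2}$. It has poles at the negative integers, so it does not extend to a sector of opening greater than $2\pi/q$ in $x$.

(b) {\em The bound $\pi/k_{r-1}$.} Let $p$ be an integer with $q/2<p<q$, and let $F$ be the time-one map of
$$
-\frac1q\Bigl(x^{q+1}\frac{\partial}{\partial x}+p\,x^{q-p}(y-x^p)\frac{\partial}{\partial y}\Bigr),
$$
which is tangent to the identity. With $z=x^{-p}$, the trajectories satisfy Euler's equation $dy/dz+y=1/z$, and $\wh y=\sum_{m\ge0}m!\,z^{-m-1}$. The linearized equation has the formal solutions $\partial\wh K$ and $(0,e^{-z})$, so $(k_1,k_2)=(p,q)$.

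The lateral Borel sums $y_\pm$ of $\wh y$ are asymptotic to it for $-\pi/2<\pm\arg z<5\pi/2$, and $(y_+-y_-)e^z$ is a nonzero constant. Suppose that there is a solution $(x,y(x))$ on a sector bisected by $\R_+$ of opening greater than $\pi/p$. The functions $f_\pm=(y-y_\pm)e^z$ are $1$-periodic in $t$, so they extend to entire functions, and their difference is a nonzero constant. Now $f_\pm$ tends to $0$ on a sector where $\pm\arg t$ is slightly greater than $\pi q/(2p)<\pi$. By periodicity, $f_\pm\to0$ as $\Imag t\to\pm\infty$. Hence both functions are bounded, and by Liouville's theorem both vanish. This is a contradiction.

(c) {\em Infinitely many singular directions.} Let $F(x,y)=(x/(1+x),\mu y+x)$ with $|\mu|\ne0,1$. Here $q=r=1$, and the Borel transform of $\wh y$ with respect to $t$ is $1/(e^{-\zeta}-\mu)$. Its poles lie on infinitely many half-lines from the origin, so $\Sigma$ cannot be finite.
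\end{remark}

\end{document}
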